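\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}

\title{Explicit spherical designs of optimal size from a stability estimate and a multi-level descent iteration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bondarenko, Radchenko and Viazovska showed by degree theory that $S^d$ carries a spherical $t$-design with $N$ points whenever $N\ge C_dt^d$, which is the optimal order. We construct such designs. We write the design conditions as an operator equation that is Lipschitz stable on a closed, convex set, and solve it by a descent iteration that can be evaluated locally. For fixed $d$, the result is a well-separated exact design, any one point of which can be computed deterministically to $p$ bits in time polynomial in $p+\log N$. We then couple a sequence of levels and obtain an infinite nested family of designs with the same properties.
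\end{abstract}

\section{Introduction}

We study the construction of spherical designs, viewed as a nonlinear operator equation for the positions of the points. We identify a closed, convex set on which this equation is stable, and show that a descent iteration started at an explicit configuration converges in that set. Each step is almost local, so one point of the design can be found without computing the others. The analysis allows for inaccurate evaluation and for points that are not permitted to move. The latter leads to a multi-level construction.

Let $d\ge2$ be fixed, let $\sigma$ be the uniform probability measure on $S=S^d\subset\R^{d+1}$, and let $\Pi_t$ be the space of real polynomials of degree at most $t$, restricted to $S$. Points $y_1,\dots,y_N\in S$ form a \emph{$t$-design} if
\begin{equation}\label{design}
 \frac1N\sum_{i=1}^NP(y_i)=\int_SP\,d\sigma\qquad\forall P\in\Pi_t .
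\end{equation}
This forces $N\ge c_dt^d$ \cite{DGS}. Korevaar and Meyers \cite{KM} conjectured that this order is attained. Bondarenko, Radchenko and Viazovska proved the conjecture \cite{BRV13}, and later showed that the points can be well separated \cite{BRV15}. Their proofs use the Brouwer degree and do not provide an efficient way of finding the points. The problem addressed here is to \emph{construct} designs of optimal order.

Products of one-dimensional rules give $O(t^{d(d+1)/2})$ points \cite{KM}, and the explicit designs of \cite{Xiang,BNOZ} are also far larger than $t^d$. With unequal weights, the optimal order is reached by linear programming \cite{MNW}. On $S^2$, numerical optimization gives excellent approximate designs \cite{SW,GP,Wom}, and interval arithmetic certifies exact ones for individual values of $t$ \cite{CFL}. Recently, Xu and Xu \cite{XX} proved that $54t^2$ points suffice on $S^2$ for every $t$. We refer to \cite{AZ} for a survey. To our knowledge, no algorithm has been proved to find designs of optimal order in time polynomial in $N$.

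Our approach is taken from de Hoop, Qiu and Scherzer \cite{HQS}. For nonlinear inverse problems, they showed that Lipschitz stability on a closed, convex set is enough for a projected steepest descent iteration to converge within an explicit radius. They also showed that levels can be chained when the error left by one level lies within the radius of the next. Our equation is underdetermined and the set of constraints is a ball in a supremum norm, so we prove the required statements directly.

The first main result is Theorem~\ref{thm:explicit}. For every $N\ge C_dt^d$ it gives a $t$-design $y_1,\dots,y_N$ with mutual distances at least $c_dN^{-1/d}$, and a deterministic algorithm that computes $y_i$ to accuracy $2^{-p}$ in
\begin{equation}\label{time}
 (p+\log N)^{O_d(1)}
\end{equation}
bit operations. In the language of derandomization, the design is \emph{strongly explicit}. The whole design is obtained in time nearly linear in $N$. Before that, we show in Theorem~\ref{thm:psd} that projected steepest descent for the functional of Sloan and Womersley \cite{SW} converges to a design in the same range of $N$.

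Several ingredients are borrowed. Area-regular partitions and $L^1$ sampling of gradients are used as in \cite{BRV13}. Writing an error of measures as a divergence goes back to Moser \cite{Moser}. Kargaev \cite{Kar} and Kolountzakis and Lev \cite{KL} used fixed point arguments to perturb the integers while keeping a spectral gap. Evaluating a few rounds of a local iteration near one site is a standard device \cite{PR}.

The second main result, Theorem~\ref{thm:multi}, concerns nested designs $X_1\subset X_2\subset\cdots$. Their existence is the subject of \cite{ZZ} and, at optimal order, of \cite{JZ}; we claim no priority for existence. We give a condition between neighboring levels under which the construction continues indefinitely. Every level has optimal order, is well separated, and is computable in time \eqref{time}.

\section{Preliminaries}

Throughout, $h=N^{-1/d}$, $N\ge2$, $t\ge1$, and distances are Euclidean. The constants have the following roles.
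\begin{enumerate}
\item $C$ and $c$ are positive, depend only on $d$, and may change from line to line. Those with a numerical subscript are fixed.
\item $\delta$ determines the radius $\rho=\delta/t$ of the set on which stability holds.
\item $\varepsilon$ is a rational upper bound for $th$, and the integer $A$ is the ratio of the sizes of neighboring levels.
\end{enumerate}
We choose $\delta$, $\varepsilon$ and $A$ in this order, depending only on $d$. Constants that enter a choice do not depend on the parameter being chosen or on later ones.

\subsection{Polynomials on the sphere}

We write $\hat z=z/|z|$ and extend $P\in\Pi_t$ by $P(z)=P(\hat z)$. Then $\nabla P(z)=\nabla P(\hat z)/|z|$, and on $S$ the components of $\nabla P$ belong to $\Pi_{t+1}$.

A scalar or vector polynomial $Q$ of degree $n$ is a trigonometric polynomial of degree at most $n$ on each great circle. Hence
\begin{equation}\label{bern}
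 |Q(x)-Q(x')|\le\tfrac\pi2n\|Q\|_\infty|x-x'|,\qquad
 |Q(\zeta)|\le Ce^{n|\operatorname{Im}\zeta|}\|Q\|_\infty
\end{equation}
for $x,x'\in S$ and for complex $\zeta$ with $\zeta\cdot\zeta=1$. For the second bound, write $\zeta=e\cos i\tau+e'\sin i\tau$ with $e,e'$ orthonormal and $0\le\tau\le|\operatorname{Im}\zeta|$.

The reproducing kernel of $\Pi_n$ is $D_n(x\cdot y)$, where
\begin{equation}\label{hyper}
 D_n(s)=\dim\Pi_n\cdot{}_2F_1\bigl(-n,n+d;\tfrac d2+1;\tfrac{1-s}2\bigr)
\end{equation}
is a multiple of the Jacobi polynomial $P_n^{(d/2,d/2-1)}$ \cite[\S4.5]{Sz}. We have $|D_n|\le\dim\Pi_n\le Cn^d$ on $[-1,1]$. In particular,
\begin{equation}\label{nik}
 \|P\|_\infty\le Ct^{d/2}\|P\|_2\le Ct^d\|P\|_1\qquad\forall P\in\Pi_t .
\end{equation}

\subsection{A localized kernel}

Kernels with subexponential decay are known \cite{IPX}. We need one that can also be evaluated quickly. Let $m_\ell=\lceil4^{-\ell}t\rceil$, and set
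\[
 g(\theta)=\prod_{\ell\ge0}\Bigl(\frac{\sin(m_\ell\theta/2)}{m_\ell\sin(\theta/2)}\Bigr)^{2^\ell},\qquad
 K(\cos\theta)=D_{3t+1}(\cos\theta)\,g(\theta)^2 .
\]
Only $O(1+\log t)$ factors differ from one. For $w,x\in S$ and $z\ne0$, put
\[
 k_w(z)=\frac{K(w\cdot\hat z)}{|z|},\qquad
 \Omega(w,x)=t^d\exp\bigl(-\tfrac16\sqrt{t|w-x|}\bigr).
\]
The weight $\Omega$ changes by a factor less than two when $x$ moves by at most $1/t$. Summation over annuli gives, for $R\ge0$ and any set $E\subset S$ with mutual distances at least $s$,
\begin{equation}\label{omega}
 \int_{t|w-x|\ge R}\Omega(w,x)\,d\sigma(x)\le Ce^{-\sqrt R/7},\qquad
 \sum_{x\in E}\Omega(w,x)\le C(t^d+s^{-d}).
\end{equation}

\begin{lemma}\label{lem:kernel}
$K$ is a polynomial of degree at most $6t$, and the following statements hold for $w,x\in S$.
\begin{enumerate}[(a)]
\item $\int K(w\cdot x)Q(w)\,d\sigma(w)=Q(x)$ for all $Q\in\Pi_{t+1}$.
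\item $|k_w(z)|+t^{-1}|\nabla k_w(z)|\le C\Omega(w,x)$ for real $z$ with $|z-x|\le1/(2t)$.
\item $k_w$ extends holomorphically to complex $z$ with $|z-x|\le1/(6t)$, and $|k_w|\le Ct^d$ there.
\item If $t|w-x|\le R$, then $K(w\cdot x)$ can be computed to $p$ bits in time polynomial in $R+p+\log t$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $g(\theta)^2=G(\cos\theta)$ for a polynomial $G$ with $G(1)=1$ and degree $\sum_\ell2^\ell(m_\ell-1)\le2t$. Applying the reproducing property of $D_{3t+1}$ to $w\mapsto G(w\cdot x)Q(w)$ gives (a).

Each quotient in $g$ has modulus at most one. Let $r=2t\sin(\theta/2)$. If $4^{\ell+1}\le r<4^{\ell+2}$, the quotient with index $\ell$ has modulus at most $2\cdot4^\ell/r\le1/2$. Thus $|g|\le2^{-2^\ell}\le e^{-\sqrt r/6}$. For $r<4$ we use $|g|\le1$. Bernstein's inequality gives $|g'|\le t$ and $|\frac{d}{d\theta}D_{3t+1}(\cos\theta)|\le Ct^{d+1}$. This proves (b), because $|z|\ge1/2$ and $|\hat z-x|\le1/t$.

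In (c), $|z\cdot z-1|<1/2$. So $z/\sqrt{z\cdot z}$ is holomorphic and lies within $C/t$ of $x$, and \eqref{bern} applies.

In (d), the $j$th term of the hypergeometric series in \eqref{hyper} is bounded by $(CR)^{2j}/j!^2$. Hence $C(R+p+\log t)$ terms and working bits suffice. The powers in $g$ are computed by repeated squaring.
\end{proof}

\subsection{An explicit partition}

We use a variant of the recursive zonal partition of \cite{Leo} in which all cell counts are given by integer formulas. Boundaries of cells are ignored.

\begin{lemma}\label{lem:part}
For every $N$ there are a partition $R_1,\dots,R_N$ of $S$ and points $a_i\in R_i$ with the following properties, where $0<c_0\le1\le C_0$.
\begin{enumerate}[(a)]
\item $\sigma(R_i)=1/N$ and $S\cap B(a_i,c_0h)\subset R_i\subset B(a_i,C_0h)$.
\item There are entire functions $\psi_i,\phi_i$ on $\mathbb C^d$ with $\psi_i\cdot\psi_i=1$, $\psi_i(0)=a_i$, and
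\[
 \int_{R_i}f\,d\sigma=\frac1N\int_{[-1,1]^d}f(\psi_i(\xi))\phi_i(\xi)\,d\xi .
\]
On the polydisc of radius two, $|\psi_i-a_i|\le C_0h$ and $|\phi_i|\le C$.
\item On $[-1,1]^d$, the functions $\psi_i,\phi_i$ can be computed to $p$ bits in time polynomial in $p+\log N$. Given $x\in S$ and $R\ge1$, one can compute, in time polynomial in $R+\log N$, a list that contains every $i$ with $|a_i-x|\le Rh$ and no $i$ with $|a_i-x|>2Rh$. It has at most $CR^d$ entries.
\end{enumerate}
\end{lemma}

\begin{proof}
We partition $S^k$ into $n\ge1$ cells by induction on $k$, starting with equal arcs for $k=1$. For $k\ge2$, write $x=(\cos\theta,x'\sin\theta)$ with $x'\in S^{k-1}$. Let $v(\theta)$ be the normalized measure of the polar cap of angle $\theta$. With $m=\max\{0,\lfloor(n/2)^{1/k}\rfloor-1\}$, cut the sphere into zones at the angles where
\[
 nv(\theta)\in\{j^k,\ n-j^k:\ 0\le j\le m\}.
\]
Consider the $j$th zone from the nearer pole, $1\le j\le m+1$. Its measure is $n_j/n$ for a positive integer $n_j\asymp j^{k-1}$. Since $v^{1/k}$ is bi-Lipschitz on $[0,\pi/2]$, its angular width is $\asymp n^{-1/k}$, and $\sin\theta\asymp jn^{-1/k}$ on the middle half of its interval. Subdivide this zone by the partition of $S^{k-1}$ into $n_j$ cells, whose scale is $n_j^{-1/(k-1)}\asymp1/j$.

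Each cell is a box in spherical coordinates. Parametrize its angles affinely by $[-1,1]^k$. This defines $\psi=(\cos\theta,\psi'\sin\theta)$ and $a=\psi(0)$. On the polydisc, $\theta$ varies by at most $Cn^{-1/k}$ and $|\sin\theta|\le Cjn^{-1/k}$. By induction, $|\psi'-a'|\le C/j$. Therefore $|\psi-a|\le Cn^{-1/k}$. The new factor of the density is $\sin^{k-1}\theta/\int_{-1}^1\sin^{k-1}\theta(\xi)\,d\xi$, which is bounded by the same estimates.

If $x\in S^k$ and $|x-a|\le cn^{-1/k}$ with $c$ small, then $\theta$ lies in the middle half of its interval and $|x'-a'|\le Cc/j$. By induction, all angles of $x$ lie in the middle halves of their intervals. This proves (a) and (b).

Number the cells zone by zone. The zone of an index is found from an integer $k$th root, and its end points by bisection for the elementary function $v$. Conversely, the index of a point within $c_0h$ of a center is found by computing its angles, applying $v$, and taking $k$th roots. Here $O(\log N)$ bits suffice, since all sines and all distances to end points that occur are at least $c/N$. To produce the list in (c), take a cubic grid whose spacing is a small multiple of $c_0h$. Apply this procedure to the radial projections of the nonzero grid points in $B(x,(R+1)h)$. Every required index appears. Discard invalid outputs and distant centers. The bound on the length follows from (a).
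\end{proof}

\section{Convergence of a projected steepest descent iteration}

In this section $N$ and $t$ are fixed, with $th\le\varepsilon$. We first treat the functional of \cite{SW}, and then pass to an equation that can be solved locally.

Let $H\subset\Pi_t$ consist of the polynomials of mean zero, with the inner product of $L^2(\sigma)$. Give $(\R^{d+1})^N$ the inner product $N^{-1}\sum_iu_i\cdot v_i$. Put $r=2C_0h$ and $Z_0=\{u:\max_i|u_i|\le r\}$. For $u\in Z_0$, define $M(u)\in H$ and $E(u)$ by
\[
 \langle M(u),P\rangle=\frac1N\sum_iP(a_i+u_i)\quad\forall P\in H,\qquad E(u)=\tfrac12\|M(u)\|_2^2 .
\]
Thus $E(u)=0$ exactly when the radial projections of the $a_i+u_i$ form a $t$-design.

\begin{theorem}\label{thm:psd}
Let $\varepsilon$ be small, and let $\Lambda=N^C$ with $C$ large. Let $u^0=0$, and let $u^{k+1}$ be the orthogonal projection of $u^k-\Lambda^{-1}\nabla E(u^k)$ onto $Z_0$. Then $u^k$ converges to a zero of $E$, and $E(u^k)\le(1-N^{-C'})^kE(0)$ for a constant $C'$.
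\end{theorem}

\begin{proof}
For $P\in H$, let $b_i$ be the supremum of $|\nabla^2P|$ on $B(a_i,r)$. By Lemma~\ref{lem:kernel}(a), $\nabla P(z)=\int k_w(z)\nabla P(w)\,d\sigma(w)$. Part (b) of that lemma and \eqref{omega} then give $N^{-1}\sum_ib_i\le Ct\|\nabla P\|_1$. On $R_i$ we have $|\nabla P|\le|\nabla P(a_i)|+rb_i$. For small $\varepsilon$, we obtain the stability estimate
\begin{equation}\label{MZ}
 \|\nabla P\|_1\le\frac2N\sum_i|\nabla P(a_i)| .
\end{equation}

Fix $u\in Z_0$ and take $P=M(u)$. Choose $v\in Z_0$ with $v_i\cdot\nabla P(a_i)=-r|\nabla P(a_i)|$. For $x\in R_i$, Taylor's formula at $a_i$ gives
\[
 \nabla P(a_i+u_i)\cdot(v_i-u_i)\le\nabla P(a_i)\cdot(v_i-x+a_i)+P(x)-P(a_i+u_i)+Cr^2b_i .
\]
Integrate over $R_i$ and sum. Using $|x-a_i|\le r/2$ and \eqref{MZ}, we find
\[
 \langle\nabla E(u),v-u\rangle\le-\bigl(\tfrac r4-Ctr^2\bigr)\|\nabla P\|_1-\|P\|_2^2\le-\gamma\sqrt{E(u)},
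\]
with $\gamma=crt^{-d/2}$. The last step uses the $L^1$ Poincar\'e inequality and \eqref{nik}.

By \eqref{bern} and \eqref{nik}, $E$ and its first two derivatives are bounded on $Z_0$ by a fixed power of $N$. So we may assume that $\nabla E$ is $\Lambda$-Lipschitz and that $\theta=\gamma\sqrt{E(u^k)}/\Lambda\le1$. The point $u^{k+1}$ minimizes over $Z_0$ the majorant
\[
 z\mapsto E(u^k)+\langle\nabla E(u^k),z-u^k\rangle+\tfrac\Lambda2\|z-u^k\|^2
\]
of $E$. Comparing with $z=u^k+\theta(v-u^k)$ and using $\|v-u^k\|\le2r\le1$, we get $E(u^{k+1})\le(1-\gamma^2/(2\Lambda))E(u^k)$. Strong convexity of the majorant gives $\frac\Lambda2\|u^{k+1}-u^k\|^2\le E(u^k)$, so the iterates converge.
\end{proof}

Every step of this iteration couples all the points. To localize it, we let the displacements be values of one vector field. Let $V=(\Pi_{6t})^{d+1}$ with the norm $\|U\|=\max_S|U|$, and let
\[
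 Z=\{U\in V:\|U\|\le\rho\},\qquad\rho=\delta/t,\qquad0<\delta\le1/20 .
\]
For $x\in S$ and $|u|\le\rho$, define $\Gamma(x,u)\in V$ by
\[
 \Gamma(x,u)(w)=u\int_0^1k_w(x+su)\,ds .
\]
This is the smoothed flux of a unit mass moving from $x$ to $x+u$. Indeed, by Lemma~\ref{lem:kernel}(a),
\begin{equation}\label{flux}
 \int\Gamma(x,u)\cdot\nabla P\,d\sigma=\int_0^1u\cdot\nabla P(x+su)\,ds=P(x+u)-P(x)\qquad\forall P\in\Pi_t .
\end{equation}

\begin{assumption}\label{ass}
We are given points $x_1,\dots,x_N\in S$, a set $J$ of frozen indices, and data $B\in V$, such that
\begin{enumerate}[(a)]
\item $|x-x_i|\le\rho$ for all $x\in R_i$;
\item $N^{-1}\sum_{i\in J}\Omega(w,x_i)\le\delta$ for all $w\in S$;
\item $\|B\|\le\rho/2$.
\end{enumerate}
\end{assumption}

With $(\mathcal KU)(w)=\int K(w\cdot x)U(x)\,d\sigma(x)$, we define $F:Z\to V$ by
\begin{equation}\label{F}
 F(U)=U-\mathcal KU+\frac1N\sum_{i\notin J}\Gamma(x_i,U(x_i)).
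\end{equation}
By Lemma~\ref{lem:kernel}(a), $U-\mathcal KU$ is orthogonal to $\nabla P$ for $P\in\Pi_t$. Hence, by \eqref{flux}, every solution of $F(U)=B$ satisfies
\begin{equation}\label{moments}
 \frac1N\sum_{i\notin J}\bigl(P(y_i)-P(x_i)\bigr)=\int B\cdot\nabla P\,d\sigma\quad\forall P\in\Pi_t,\qquad
 y_i=\frac{x_i+U(x_i)}{|x_i+U(x_i)|}.
\end{equation}
The term $U-\mathcal KU$ thus has no effect on the moments. Its purpose is to make $F$ stably invertible without a sharp spectral projection, which would not be local.

\begin{algorithm}\label{alg:1}
Put $\eta_k=2^{-k-2}\rho$.
\begin{enumerate}
\item[(S0)] Set $U_0=0$ and $k=0$.
\item[(S1)] Choose any $U_{k+1}\in V$ within distance $\eta_k$ of $U_k-(F(U_k)-B)$. Increase $k$ by one and repeat.
\end{enumerate}
\end{algorithm}

\begin{theorem}\label{thm:conv}
There is $\delta=\delta(d)$ such that, under Assumption~\ref{ass},
\begin{equation}\label{stab}
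 \|U-\tilde U\|\le\tfrac43\|F(U)-F(\tilde U)\|\qquad\forall U,\tilde U\in Z .
\end{equation}
The equation $F(U)=B$ has a unique solution $U^\dagger\in Z$, and the points in \eqref{moments} satisfy $|y_i-x_i|\le3\|B\|$. The iterates of Algorithm~\ref{alg:1} stay in $Z$, and $\|U_k-U^\dagger\|\le2^{-k}\rho$.
\end{theorem}

\begin{proof}
Let $U\in Z$, $W\in V$ and $u=U(x_i)$. The derivative of $\Gamma(x_i,U(x_i))(w)$ in the direction $W$ is
\[
 T_i(w)=W(x_i)\int_0^1k_w(x_i+su)\,ds+u\int_0^1s\,\nabla k_w(x_i+su)\cdot W(x_i)\,ds .
\]
For $x\in R_i$ we have $|x_i+su-x|\le2\delta/t$. Also, $|W(x_i)-W(x)|\le C\delta\|W\|$ by \eqref{bern}. Lemma~\ref{lem:kernel}(b) yields
\[
 |T_i(w)-K(w\cdot x)W(x)|\le C\delta\,\Omega(w,x)\|W\| .
\]
Now
\[
 (DF(U)W-W)(w)=\sum_{i\notin J}\int_{R_i}\bigl(T_i(w)-K(w\cdot x)W(x)\bigr)d\sigma(x)-\sum_{i\in J}\int_{R_i}K(w\cdot x)W(x)\,d\sigma(x).
\]
The first sum is bounded by $C\delta\|W\|$ because of \eqref{omega}. So is the second, by Assumption~\ref{ass}(a) and (b). Fix $\delta$ so that $\|DF-I\|\le1/4$ on $Z$. Since $Z$ is convex, $I-F$ is Lipschitz there with constant $1/4$. This implies \eqref{stab}.

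As $F(0)=0$, the map $U\mapsto U-F(U)+B$ is a contraction of $Z$ into the ball of radius $3\rho/4$. Its fixed point is $U^\dagger$. By \eqref{stab}, $\|U^\dagger\|\le\frac43\|B\|$, and so $|y_i-x_i|\le2\|U^\dagger\|\le3\|B\|$. The iterates stay in $Z$ because $\eta_k\le\rho/4$. The error bound follows by induction from
\[
 \|U_{k+1}-U^\dagger\|\le\tfrac14\|U_k-U^\dagger\|+\eta_k .\qedhere
\]
\end{proof}

\begin{remark}
Step (S1) is a steepest descent step for $\frac12\|F(U)-B\|_{L^2}^2$ in which the derivative $DF$ is replaced by the identity. The proof shows that no projection onto $Z$ is ever needed, and that errors made in one step are damped by later steps.
\end{remark}

From now on,
\begin{equation}\label{tN}
 t=t(N)=\lfloor\varepsilon N^{1/d}\rfloor\ge1,
\end{equation}
so that $\varepsilon/2\le th\le\varepsilon$. We take $\varepsilon$ so small that $C_0h\le\rho$. Our data will have the form $B=\sum_lB_l$, where each $B_l$ is one of
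\begin{equation}\label{types}
 0,\qquad\int_{R_l}\Gamma(a_l,x-a_l)\,d\sigma(x),\qquad-\frac1N\Gamma(x_l,q_l-x_l)\quad\text{with }|q_l-x_l|\le\rho .
\end{equation}
The \emph{input at $l$} consists of whether $l\in J$, the type of $B_l$, and approximations of $x_l$ and, if present, $q_l$.

\begin{lemma}\label{lem:local}
Let Assumption~\ref{ass} hold with such data, and put $L=p+\lceil\log_2N\rceil$. For $i\notin J$, the point $y_i$ can be computed to accuracy $2^{-p}$ in time polynomial in $L$. The computation uses only the inputs at indices $l$ with $|a_l-a_i|\le CL^3h$, and only to accuracy $2^{-p}N^{-C}$.
\end{lemma}

\begin{proof}
We describe $p+2$ steps of Algorithm~\ref{alg:1} on the whole sphere, each with error at most $\eta=2^{-p-3}\rho$. We then count the part of this computation that is needed for $y_i$.

Each iterate is defined exactly by finite lists $\mathcal L_l^k$ of pairs of rational vectors:
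\begin{equation}\label{lists}
 U_k(w)=\frac1N\sum_l\sum_{(z,b)\in\mathcal L_l^k}k_w(z)\,b,\qquad|z-a_l|\le3\rho,\qquad\sum_{(z,b)\in\mathcal L_l^k}|b|\le C\rho .
\end{equation}
The lists are empty for $k=0$. The next iterate has to approximate
\[
 \sum_l\Bigl(\int_{R_l}k_w(x)U_k(x)\,d\sigma(x)-\frac{\mathbf 1_{l\notin J}}N\Gamma(x_l,U_k(x_l))(w)+B_l(w)\Bigr).
\]
By Lemma~\ref{lem:part}(b), each of these terms is $N^{-1}$ times the integral of a function $k_w(z(\xi))b(\xi)$ over $[-1,1]^e$, with $e\le d+1$. On the polydisc of radius two, $z$ and $b$ are holomorphic, $|z-a_l|\le\frac52\rho$, and $|b|\le C\rho$. Here we used $U_k\in Z$ and \eqref{bern}. We make three approximations.

First, replace each integral by the tensor Gauss--Legendre rule with $m$ nodes in each variable. By Lemma~\ref{lem:kernel}(c) and truncation of the Taylor series, the total error is at most $C4^{-m}t^d\rho$, uniformly in $w$. This is below $\eta/3$ for $m=\lceil CL\rceil$.

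Second, the resulting coefficients for cell $l$ involve values of $U_k$ at points within $\rho$ of $a_l$. Compute these values from \eqref{lists}, keeping only the cells $l'$ in a list given by Lemma~\ref{lem:part}(c) with center $a_l$ and $R=CL^2$. By Lemma~\ref{lem:kernel}(b), \eqref{omega} and $th\ge\varepsilon/2$, the omitted part is at most $\rho2^{-C'L}$. We can make $C'$ as large as we wish by increasing $C$. An error $\tau$ in all these values changes the new iterate by at most $N^C\tau$, so this effect is below $\eta/3$.

Third, use the approximate inputs, evaluate the kernels by Lemma~\ref{lem:kernel}(d), and round all nodes and coefficients to rationals. Again, errors are amplified within this step by at most a fixed power of $N$, by \eqref{bern} and Lemma~\ref{lem:kernel}(b). Thus inputs of accuracy $2^{-p}N^{-C}$ and rationals with $O(L)$ bits keep this effect below $\eta/3$.

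The rounded nodes and coefficients form $\mathcal L_l^{k+1}$. The Gauss weights are positive and $\|U_k\|\le\rho$, so the bounds in \eqref{lists} hold again with the same constant. By Theorem~\ref{thm:conv}, $U_{k+1}\in Z$, and finally $\|U_{p+2}-U^\dagger\|\le2^{-p-2}\rho$. One more truncated evaluation gives $y_i$ to accuracy $2^{-p}$.

Each list has $O(L^{d+1})$ entries. It is computed in polynomial time from the input at its own index and the previous lists within distance $CL^2h$. Hence only lists within distance $C(p+3)L^2h\le CL^3h$ of $a_i$ are needed. There are $O(L^{3d})$ of them in each of the $p+2$ steps, and each is computed once.
\end{proof}

\begin{theorem}\label{thm:explicit}
For every $d\ge2$ there are $\varepsilon>0$ and a deterministic algorithm with the following property. For each $N\ge\varepsilon^{-d}$ there is a $t(N)$-design $Y_N=\{y_1,\dots,y_N\}\subset S^d$ with
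\[
 |y_i-y_l|\ge\tfrac12c_0N^{-1/d}\quad(i\ne l),\qquad|y_i-a_i|\le CN^{-1/d},
\]
and on input $(N,i,p)$ the algorithm returns $y_i$ to accuracy $2^{-p}$ in time polynomial in $p+\log N$. In particular, $Y_N$ is a $t$-design whenever $N\ge\varepsilon^{-d}t^d$.
\end{theorem}

\begin{proof}
Take $x_i=a_i$, $J=\emptyset$ and
\[
 B=\sum_l\int_{R_l}\Gamma(a_l,x-a_l)\,d\sigma(x).
\]
By Lemma~\ref{lem:kernel}(b) and \eqref{omega}, $\|B\|\le C_1h$. Put $C_2=C_0+3C_1$ and require
\begin{equation}\label{eps}
 2C_2\varepsilon\le\delta,\qquad\text{so that}\qquad2C_2h\le\rho .
\end{equation}
Then Assumption~\ref{ass} holds. By \eqref{flux},
\[
 \int B\cdot\nabla P\,d\sigma=\int P\,d\sigma-\frac1N\sum_lP(a_l).
\]
Hence \eqref{moments} is exactly \eqref{design}. Theorem~\ref{thm:conv} gives $|y_i-a_i|\le3C_1h$, and Lemma~\ref{lem:local} gives the running time.

For the separation, note that $y_i=\Phi(a_i)$, where $\Phi(x)$ is the radial projection of $x+U^\dagger(x)$. The function $(x,u)\mapsto(x+u)/|x+u|-\hat x$ has bounded derivative in $u$, and derivative $O(|u|)$ in $x$. By \eqref{bern}, $\Phi-\mathrm{id}$ is therefore Lipschitz on $S$ with constant $Ct\|U^\dagger\|\le C\varepsilon$. For small $\varepsilon$, it follows that $|y_i-y_l|\ge\frac12|a_i-a_l|\ge\frac12c_0h$.
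\end{proof}

\begin{remark}
The set $Y_N$ is an exact design and does not depend on $p$. It is defined by the unique solution of $F(U)=B$ in $Z$. Separate calls of the algorithm therefore approximate points of one and the same design.
\end{remark}

\section{Extension to a multi-level algorithm}

We now consider levels of sizes $N_n=A^n$, $n\ge1$, where $A\ge\varepsilon^{-d}$, and write $h_n=N_n^{-1/d}$. The points of one level will be frozen in the next.

\begin{algorithm}\label{alg:2}\mbox{}
\begin{enumerate}
\item[(S0)] Set $X_1=Y_{N_1}$ and $n=1$.
\item[(S1)] Put $N=N_{n+1}$, $h=h_{n+1}$ and $t=t(N)$. Let $x_1,\dots,x_N$ be the points of $Y_N$. For each $q\in X_n$, select an index $i(q)$ with
\begin{equation}\label{near}
 |q-x_{i(q)}|\le\min_l|q-x_l|+c_0h/10,
\end{equation}
and let $J$ be the set of selected indices.
\item[(S2)] Solve $F(U)=B$ by Algorithm~\ref{alg:1}, with frozen set $J$ and
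\[
 B=-\frac1N\sum_{q\in X_n}\Gamma(x_{i(q)},q-x_{i(q)}).
\]
The $i$th point of $X_{n+1}$ is $q$ if $i=i(q)$, and is $y_i$ from \eqref{moments} if $i\notin J$. Increase $n$ by one and return to (S1).
\end{enumerate}
\end{algorithm}

\begin{theorem}\label{thm:multi}
There is $\kappa=\kappa(d)>0$ with the following property. Let $\varepsilon$ be small enough for Theorem~\ref{thm:explicit}, and let neighboring levels satisfy
\begin{equation}\label{couple}
 \varepsilon^d+\frac{N_n}{N_{n+1}}\le\kappa .
\end{equation}
Then Algorithm~\ref{alg:2} produces sets $X_1\subset X_2\subset\cdots$ such that
\begin{enumerate}[(a)]
\item $X_n$ is a design of strength $\lfloor\varepsilon N_n^{1/d}\rfloor$ with $N_n$ points;
\item the mutual distances in $X_n$ are at least $c_0h_n/10$;
\item for a suitable deterministic rule in (S1), the $i$th point of $X_n$ can be computed to accuracy $2^{-p}$ in time polynomial in $p+\log N_n$.
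\end{enumerate}
\end{theorem}

The proof proceeds level by level. Separation on level $n$ and \eqref{couple} make the frozen points sparse on level $n+1$. The error that they introduce is then within the radius of convergence, and the correction is small enough to preserve separation.

\begin{proof}
Statements (a) and (b) hold for $n=1$. Assume them for $n$, and use the notation of (S1).

Every point of $R_l$ is within $C_2h$ of $x_l$. This gives Assumption~\ref{ass}(a) and, by \eqref{near} and \eqref{eps},
\[
 |q-x_{i(q)}|\le2C_2h\le\rho .
\]
For small $\kappa$ we have $4C_2h\le c_0h_n/20$. Thus the indices $i(q)$ are distinct, and the points $x_{i(q)}$ have mutual distances at least $c_0h_n/20$. From \eqref{omega} and Lemma~\ref{lem:kernel}(b) we obtain
\[
 \frac1N\sum_{i\in J}\Omega(w,x_i)\le C\,\frac{t^d+N_n}N\le C\kappa,\qquad\|B\|\le C\kappa h .
\]
Choose $\kappa$ so that the first bound is at most $\delta$ and the second is at most $c_0h/30$. Then Assumption~\ref{ass} holds, and Theorem~\ref{thm:conv} gives $|y_l-x_l|\le c_0h/10$ for $l\notin J$. By \eqref{flux} and \eqref{moments},
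\[
 \sum_{l\notin J}P(y_l)+\sum_{q\in X_n}P(q)=\sum_{l=1}^NP(x_l)=N\int P\,d\sigma\qquad\forall P\in\Pi_t .
\]
This is (a) for $n+1$.

For $l\notin J$ and $q\in X_n$, the separation of $Y_N$ and \eqref{near} give
\[
 c_0h/2\le|x_l-x_{i(q)}|\le2|x_l-q|+c_0h/10 .
\]
So $|x_l-q|\ge c_0h/5$ and $|y_l-q|\ge c_0h/10$. Two moved points are at least $c_0h/2-c_0h/5$ apart, and two frozen points are at least $c_0h_n/10$ apart. This proves (b). We also see that the $i$th point of $X_{n+1}$ lies within $3C_2h$ of the $i$th center of the partition for $N_{n+1}$.

For (c), we define a deterministic procedure $\mathcal Q(n,i,p)$ recursively. For $n=1$, it is the algorithm of Theorem~\ref{thm:explicit}. Let $q$ be the $l$th point of $X_n$. To select $i(q)$, call $\mathcal Q(n,l,p_n)$ with $p_n=\lceil\log_2N_{n+1}\rceil+C$. List the centers on level $n+1$ within $Ch_{n+1}$ of the result, and compute the corresponding points of $Y_{N_{n+1}}$ to $p_n$ bits. Select the closest, breaking ties by the index. This rule satisfies \eqref{near}. It does not depend on the accuracy requested later, so it defines the sets $X_n$ unambiguously.

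The procedure $\mathcal Q(n+1,i,p)$ passes to level $n$ if $i\in J$, and applies Lemma~\ref{lem:local} otherwise. To find the input at an index $j$, it lists the $O(1)$ centers on level $n$ within $Ch_n$ of $a_j$, and computes $i(q)$ for the corresponding points $q$. Thus it makes only calls $\mathcal Q(n,l,p')$ in which $p'\le p+Cn$ and the center with index $l$ is within $C(p+n)^3h_n$ of $a_i$. Its remaining work is polynomial in $p+n$.

Now start from $\mathcal Q(n,i,p)$. All descendant calls have accuracy parameter at most $\bar p=p+Cn^2$. Those on level $m$ have centers within
\[
 C\bar p^{\,3}(h_m+h_{m+1}+\cdots)\le C\bar p^{\,3}h_m
\]
of the original center. Hence there are at most $Cn\bar p^{\,3d+1}$ distinct calls. We store their results and execute each only once. Since $n\le\log_2N_n$, this proves (c).
\end{proof}

\begin{remark}
Condition \eqref{couple} plays the role of the condition between neighboring levels in \cite{HQS}. Here the stability constant in \eqref{stab} is the same on all levels, while the radius $\rho$ shrinks in proportion to $h_n$. The error passed on by the previous level shrinks at the same rate.
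\end{remark}

\begin{example}
For $s>d/2$, the equal-weight rule of a $t$-design has worst-case error $O(t^{-s})$ on the unit ball of the Sobolev space $H^s(S^d)$ \cite{BH}. Thus the single family $(X_n)$ attains the optimal rate $N_n^{-s/d}$ for every $s>d/2$. All function values can be reused on the next level, and a uniformly random node can be generated without storing the rule.
\end{example}

\section{Discussion}

We have replaced the topological step in the existence theory of optimal spherical designs by a stability estimate on a closed, convex set. For the functional of \cite{SW}, stability gives convergence of projected steepest descent in a number of steps polynomial in $N$ and in the number of digits. For the operator \eqref{F}, it gives an iteration that is local and tolerates errors. This yields strongly explicit designs of optimal order in every fixed dimension, and nested families of them.

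The constant $\varepsilon^{-d}$ and the exponent in \eqref{time} depend on $d$, and we have not optimized them. In particular, we do not improve the numerical constant of \cite{XX}, and we make no claim about the conjecture of Hardin and Sloane \cite{HS} that $t^2/2+o(t^2)$ points suffice on $S^2$. Our stability estimate requires the points to sample each component of a vector field of degree $6t$, which is impossible at such densities.

\end{document}
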